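\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\usepackage[margin=1in]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\setlist[enumerate]{leftmargin=*,label=\rm{(\arabic*)}}
\allowdisplaybreaks

\title{Delocalization of Eigenvectors of Ramanujan Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
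We prove that every eigenvector of a Ramanujan graph with non-zero eigenvalue is supported on a positive proportion of the vertices. No assumption on the girth is needed, and the statement holds over every field. For the eigenvalue zero it is false, by work of Kamber and Kaufman. In the bulk of the spectrum and away from zero, we show that all normalized $L^p$-norms of an eigenvector with $p<2$ are comparable. We also find the exact size of the second eigenvalue at which localized eigenvectors with non-zero eigenvalue first occur, estimate how this threshold grows with the eigenvalue, and give an application to quaternionic modular forms.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Ramanujan graphs, first constructed by Lubotzky, Phillips, and Sarnak \cite{LPS} and by Margulis \cite{Ma}, are optimal expanders and a standard discrete model for quantum chaos. They are defined by a condition on their eigenvalues, and much less is known about their eigenvectors. Throughout, $d\ge2$ and $G$ is a $(d+1)$-regular graph on a set $V$ of $n$ vertices. Its adjacency operator $A$ has eigenvalues $d+1=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_n$. A connected graph $G$ is {\it Ramanujan} if all eigenvalues other than $\pm(d+1)$ lie in $[-2\sqrt d,2\sqrt d]$.

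Eigenvectors of random regular graphs are completely delocalized \cite{HY}, and Anantharaman and Le Masson \cite{AL} proved that most eigenvectors of an expander with few short cycles are equidistributed. For an individual eigenvector of a given graph, Brooks and Lindenstrauss \cite{BL} showed that large girth forces some spreading. In the form obtained by Ganguly and Srivastava \cite{GS}, their result says that a set $S$ which carries a fraction $\varepsilon$ of the $\ell^2$-mass of an eigenvector satisfies
\begin{equation}\label{eq:GS}
|S|\ge \frac{\varepsilon}{2d^2}\, d^{\frac{\varepsilon}{4}\operatorname{girth}(G)}.
\end{equation}
As the girth is at most $2\log_d(n)+O(1)$, the right-hand side is always $O(\sqrt n)$, even if $S$ is the whole support.

There are also examples of localization. For primes $d$, Alon, Ganguly, and Srivastava \cite{AGS} constructed graphs of logarithmic girth with eigenvectors that are supported on $O(n^{\frac16})$ vertices. The corresponding eigenvalues are dense in $(-2\sqrt d,2\sqrt d)$. These graphs are not Ramanujan, but they satisfy
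\begin{equation}\label{eq:AGS}
\lambda_2\le\frac{3}{\sqrt2}\sqrt d=2.121\ldots\sqrt d.
\end{equation}
For odd prime powers $d$, Kamber and Kaufman \cite{KK} then found arithmetic Ramanujan graphs with an eigenvector that is supported on $O(\sqrt n)$ vertices. Its eigenvalue is $0$, and they pointed out that their method yields no other eigenvalue.

These results leave open whether a Ramanujan graph can have a localized eigenvector with non-zero eigenvalue and, in particular, whether the constant in \eqref{eq:AGS} can be lowered to $2$. We show that the answer to both questions is no. For $p>0$ and $f\colon V\to\R$, define the normalized (quasi-)norm
\[
\|f\|_p:=\left(\frac1n\sum_{v\in V}|f(v)|^p\right)^{\frac1p}.
\]
Eigenvectors are real unless stated otherwise. In the bulk of the spectrum, we obtain delocalization on the scale of the whole graph.

\begin{theorem}\label{thm:Lp}
Let $I\subset(-2\sqrt d,2\sqrt d)\setminus\{0\}$ be compact and let $0<p<q<2$. There exist $\delta,C>0$, depending only on $d$, $I$, $p$, and $q$, such that the following hold if $\lambda_2\le2\sqrt d+\delta$ and $f$ is an eigenvector of $G$ with eigenvalue in $I$.
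\begin{enumerate}
\item We have $\|f\|_q\le C\|f\|_p$.
\item For every $S\subset V$, we have
\[
\sum_{v\in S}|f(v)|^p\le C^p\left(\frac{|S|}{n}\right)^{1-\frac pq}\sum_{v\in V}|f(v)|^p.
\]
\end{enumerate}
\end{theorem}

Hence a positive proportion of the entries are almost as large as those of a perfectly flat vector.

\begin{corollary}\label{cor:flat}
Let $I$ be as in Theorem~\ref{thm:Lp} and let $\varepsilon>0$. There exists $c=c(d,I,\varepsilon)>0$ such that every eigenvector $f$ of a Ramanujan graph with eigenvalue in $I$ and $\sum_vf(v)^2=1$ satisfies $|f(v)|\ge cn^{-\frac12-\varepsilon}$ for at least $cn$ vertices $v$.
\end{corollary}

For the support, we can treat all non-zero eigenvalues at once. Let $\theta_d$ be the positive root of $x^3-(d-1)x-d$, so that $\sqrt d<\theta_d<d$, and set
\begin{equation}\label{def:mu-star}
\mu_d^*:=\theta_d+\frac d{\theta_d}=\sqrt{4d+\left(\frac{\theta_d-1}{\theta_d+1}\right)^2}>2\sqrt d.
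\end{equation}

\begin{theorem}\label{thm:support}
Let $0\le\mu<\mu_d^*$. There exists $c=c(d,\mu)>0$ such that the following hold if $\lambda_2\le\mu$.
\begin{enumerate}
\item If $K$ is any field and $f\colon V\to K$ is a non-zero solution of $Af=\lambda f$ with $\lambda\in K^\times$, then
\[
|\supp(f)|\ge cn.
\]
\item If $G$ is simple and $0<|S|<cn$, then there is a vertex whose closed neighborhood contains exactly one element of $S$.
\end{enumerate}
In particular, both statements hold for all Ramanujan graphs, with $c$ depending only on $d$.
\end{theorem}

\begin{remark}
The examples in \cite{KK} show that $\lambda=0$ has to be excluded in Theorems~\ref{thm:Lp} and~\ref{thm:support}, and that part {\rm(2)} of Theorem~\ref{thm:support} fails for open neighborhoods. Thus a Ramanujan graph need not be a unique-neighbor expander (see \cite{AC}), but it becomes one once a loop is added at each vertex.
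\end{remark}

The difference $\mu_d^*-2\sqrt d$ tends to $0$ as $d\to\infty$. Our next result shows that larger eigenvalues are harder to localize.

\begin{theorem}\label{thm:large}
Let $d\ge5$, $\Lambda>0$, and $\mu\ge0$ with
\[
\mu^2<4d+\Lambda^2\left(\frac{\sqrt d-2}{\sqrt d+4\Lambda}\right)^2.
\]
There exists $c=c(d,\Lambda,\mu)>0$ such that, if $\lambda_2\le\mu$, then every eigenvector of $G$ whose eigenvalue satisfies $|\lambda|\ge\Lambda$ is supported on at least $cn$ vertices.
\end{theorem}

\begin{remark}\label{rmk:AGS}
Taking $\Lambda$ close to $2\sqrt d$, we see that for large $d$ the constant $\frac3{\sqrt2}$ in the theorem of Alon, Ganguly, and Srivastava cannot be replaced by a constant smaller than $\frac{2\sqrt{82}}9=2.012\ldots$.
\end{remark}

To describe how sharp these bounds are, we define the {\it localization threshold} of $\lambda\in\R$ by
\[
\mu_d(\lambda):=\inf\,\liminf_{j\to\infty}\lambda_2(G_j).
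\]
Here the infimum runs over all sequences of $(d+1)$-regular graphs $G_j$ which have a $\lambda$-eigenvector supported on a proportion $o(1)$ of the vertices, and $\inf\emptyset:=\infty$.

\begin{theorem}\label{thm:sharp}
Let $d\ge2$.
\begin{enumerate}
\item For $\lambda\ne0$, we have $\mu_d(\lambda)\ge\mu_d^*$, with equality for $\lambda=\pm1$.
\item If $\lambda>0$ is the spectral radius of a connected simple graph with degrees at most $d+1$, then
\[
\lambda^2\left(1-\frac{12\lambda}{\sqrt d}\right)\le\mu_d(\lambda)^2-4d\le\lambda^2.
\]
\item For $\lambda$ in a dense subset of $[-2\sqrt d,2\sqrt d]$, we have
\[
\frac{\max\left(1,\lambda^2\right)}{36^2}\le\mu_d(\lambda)^2-4d\le\lambda^2+4.
\]
The lower bound holds whenever $0<|\lambda|\le2\sqrt d$.
\end{enumerate}
All upper bounds are realized by sequences of simple graphs whose girth tends to infinity.
\end{theorem}

Since Theorem~\ref{thm:support} holds over any field, it applies to modular forms modulo primes. Let $\mathcal O$ be an Eichler order of level $M$ in a definite quaternion algebra over $\Q$ of discriminant $D$, and let $\Cl(\mathcal O)$ be its set of right ideal classes. The zeros of Hecke eigenforms on $\Cl(\mathcal O)$ are related to central $L$-values and to supersingular zeros of divisor polynomials. They were studied by Martin and Wiebe \cite{MW} and by Kazalicki and Kohen \cite{KaKo}.

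\begin{theorem}\label{thm:quat}
For every prime $\ell$ there exists $c_\ell>0$, independent of $D$ and $M$, with the following property. If $\ell\nmid DM$, $K$ is a field, and $\varphi\colon\Cl(\mathcal O)\to K$ is an eigenfunction of the Hecke operator $T_\ell$ with non-zero eigenvalue, then $\varphi$ is non-zero on at least $c_\ell|\Cl(\mathcal O)|$ classes.
\end{theorem}

Our method builds on Kahale's spectral bounds for small sets \cite{Ka}. Kamber and Kaufman \cite[Section~5]{KK} rederived such bounds by counting non-backtracking paths, and Hsieh, McKenzie, Mohanty, and Paredes \cite[Section~5]{HMMP} proved that non-backtracking paths in a small subgraph of a Ramanujan graph grow at a rate of at most $\sqrt d+o(1)$. Proposition~\ref{prop:key} below is a version of this principle for functions in place of subgraphs. An eigenvector in the bulk always gives the rate $\sqrt d$, which is just too small to be of use. The new step is to show that suitable fractional powers of the eigenvector give a strictly larger rate if $\lambda\ne0$. For the upper bounds in Theorem~\ref{thm:sharp}, we use the doubling construction of \cite{GS,AGS} and insert the resulting graph into an expander, as in \cite{Ka,AGS,MM}.

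Section~\ref{sec:prelim} collects what we need about non-backtracking paths, random regular graphs, and Brandt matrices. In Section~\ref{sec:key}, we prove a reverse H\"older inequality for subsolutions of the non-backtracking operator, and in Section~\ref{sec:sub} we attach three subsolutions to an eigenvector. Theorem~\ref{thm:Lp} and Corollary~\ref{cor:flat} are deduced in Section~\ref{sec:Lp}, and Theorems~\ref{thm:support}, \ref{thm:large}, and~\ref{thm:quat} in Section~\ref{sec:support}. Section~\ref{sec:sharp} contains the proof of Theorem~\ref{thm:sharp}, and Section~\ref{sec:conclusion} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and non-backtracking paths}
A graph consists of a set $V$, a set $E$ of directed edges with origin and terminus maps $o,t\colon E\to V$, and an involution $e\mapsto\overline e$ with $o(\overline e)=t(e)$. We allow loops, multiple edges, and $\overline e=e$. The graph is $(d+1)$-regular if each vertex is the origin of $d+1$ edges, and
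\[
Af(v):=\sum_{o(e)=v}f(t(e)).
\]
With these conventions, every symmetric matrix with entries in $\N_0$ and row sums $d+1$ is the adjacency matrix of a $(d+1)$-regular graph. We write $\langle\cdot,\cdot\rangle$ for the inner product with respect to counting measure, both on $V$ and on $E$.

An edge $e'$ is a {\it successor} of $e$, written $e\to e'$, if $o(e')=t(e)$ and $e'\ne\overline e$. The {\it non-backtracking operator} is
\[
Bu(e):=\sum_{e\to e'}u(e').
\]
All row and column sums of $B$ equal $d$. If $Af=\lambda f$, then for every $e\in E$
\begin{equation}\label{eq:eigen}
\sum_{e\to e'}f(t(e'))=\lambda f(t(e))-f(o(e)).
\end{equation}

Let $A_0$ be the identity matrix and, for $k\in\N$, let $A_k(v,w)$ be the number of paths $e_1\to\dots\to e_k$ from $v$ to $w$. Then $A_k=P_k(A)$, where $P_0(x)=1$, $P_1(x)=x$, and
\begin{equation}\label{eq:rec}
xP_1(x)=P_2(x)+(d+1)P_0(x),\qquad xP_k(x)=P_{k+1}(x)+dP_{k-1}(x)\quad(k\ge2).
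\end{equation}
Equivalently, $\sum_{k\ge0}P_k(x)T^k=\frac{1-T^2}{1-xT+dT^2}$. For $\theta>\sqrt d$, this gives
\begin{equation}\label{eq:Pk}
P_k\left(\theta+\frac d\theta\right)\le\sum_{j=0}^k\theta^{k-j}\left(\frac d\theta\right)^j\le\frac{\theta^{k+1}}{\theta-\frac d\theta}.
\end{equation}

\subsection{Almost Ramanujan graphs of large girth}
Fix $\varepsilon>0$ and $g\in\N$. By Friedman's theorem \cite{Fr}, a uniformly random simple $(d+1)$-regular graph on an even number $n$ of vertices satisfies $\max(\lambda_2,|\lambda_n|)\le2\sqrt d+\varepsilon$ with probability tending to $1$. The probability that its girth exceeds $g$ tends to a positive limit \cite{Bo}. This yields the following.

\begin{lemma}\label{lem:Friedman}
For $\varepsilon>0$ and $g\in\N$, there are arbitrarily large simple $(d+1)$-regular graphs of girth greater than $g$ with $\max(\lambda_2,|\lambda_n|)\le2\sqrt d+\varepsilon$.
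\end{lemma}

\subsection{Brandt matrices}\label{subsec:Brandt}
Let $\mathcal O$, $D$, and $M$ be as in the introduction and let $\ell\nmid DM$ be prime. We use the following standard facts (see \cite{Pi} and \cite[Chapter~41]{Vo}).
\begin{enumerate}
\item The operator $T_\ell$ is given by the Brandt matrix, which has entries in $\N_0$ and row sums $\ell+1$. It is symmetric if the left orders of all ideal classes have unit group $\{\pm1\}$.
\item The eigenvalue $\ell+1$ of the Brandt matrix is simple. All other eigenvalues are eigenvalues of $T_\ell$ on cusp forms of weight two and hence have absolute value at most $2\sqrt\ell$.
\item Let $r\nmid\ell DM$ be prime and let $\mathcal O'\subset\mathcal O$ be an Eichler order of level $Mr$. Pullback along the natural map $\Cl(\mathcal O')\to\Cl(\mathcal O)$ commutes with $T_\ell$. The fiber over a class is the set of orbits on $\mathbb P^1(\mathbb F_r)$ of the unit group of its left order modulo $\pm1$, and this group has order at most $12$.
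\end{enumerate}

\section{A reverse H\"older inequality}\label{sec:key}

\begin{definition*}
Let $\theta>0$. A function $u\colon E\to[0,\infty)$ is called a {\it $\theta$-subsolution} if $Bu\ge\theta u$ pointwise.
\end{definition*}

On a good expander, subsolutions with $\theta>\sqrt d$ are spread out.

\begin{proposition}\label{prop:key}
Let $\theta>\sqrt d$ and $0\le\mu<\theta+\frac d\theta$. There exists $c=c(d,\theta,\mu)>0$ such that, if $\lambda_2\le\mu$, then every $\theta$-subsolution $u$ satisfies
\[
\left(\sum_{e\in E}u(e)\right)^2\ge cn\sum_{e\in E}u(e)^2.
\]
In particular, if $u\ne0$, then $|\supp(u)|\ge cn$.
\end{proposition}

\begin{proof}
Set $x:=\theta+\frac d\theta$, $\gamma:=\theta-\frac d\theta>0$, and
\[
g_+(v):=\sum_{o(e)=v}u(e),\qquad g_-(v):=\sum_{t(e)=v}u(e).
\]
For $k\in\N_0$, the quantity $\langle u,B^{k+1}u\rangle$ is the sum of $u(e_0)u(e_{k+1})$ over all paths $e_0\to\dots\to e_{k+1}$. If we allow backtracking in the first and in the last step, then the sum can only increase, and it becomes $\langle g_-,A_kg_+\rangle$. Since $B$ has non-negative entries, we also have $B^{k+1}u\ge\theta^{k+1}u$. Thus, by \eqref{eq:Pk},
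\[
\langle g_-,P_k(A)g_+\rangle\ge\theta^{k+1}\langle u,u\rangle\ge\gamma P_k(x)\langle u,u\rangle.
\]
By \eqref{eq:rec}, the polynomial $(X+d+1)^m$ is a linear combination of the $P_k(X)$ with non-negative coefficients. Hence, for $m\in\N$,
\begin{equation}\label{eq:lower}
\left\langle g_-,(A+d+1)^mg_+\right\rangle\ge\gamma(x+d+1)^m\langle u,u\rangle.
\end{equation}

On the orthogonal complement of the constant functions, the spectrum of $A+d+1$ lies in $[0,\mu+d+1]$. Moreover, $\sum_vg_\pm(v)=\sum_eu(e)$ and $\langle g_\pm,g_\pm\rangle\le(d+1)\langle u,u\rangle$. Therefore
\begin{equation}\label{eq:upper}
\left\langle g_-,(A+d+1)^mg_+\right\rangle\le\frac{(2d+2)^m}{n}\left(\sum_{e\in E}u(e)\right)^2+(d+1)(\mu+d+1)^m\langle u,u\rangle.
\end{equation}
As $x>\mu$, we may fix $m=m(d,\theta,\mu)$ with $\gamma(x+d+1)^m\ge(d+2)(\mu+d+1)^m$. Comparing \eqref{eq:lower} and \eqref{eq:upper} gives the inequality with $c=2^{-m}$. The bound for the support follows from the Cauchy--Schwarz inequality.
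\end{proof}

\section{Subsolutions attached to eigenvectors}\label{sec:sub}
The results of this section are local and hold for every $(d+1)$-regular graph.

\subsection{Exponents close to one}
Let $Af=\lambda f$ with $|\lambda|<2\sqrt d$, and let $z$ be the root of $z^2-\lambda z+d$ with $\Im(z)>0$. Then $|z|=\sqrt d$. Define
\begin{equation}\label{def:F}
F(e):=zf(t(e))-f(o(e)).
\end{equation}
This is the classical way to pass from eigenvectors of $A$ to those of $B$ (see e.g. \cite{LP}). Indeed, \eqref{eq:eigen} gives
\begin{equation}\label{eq:BF}
BF(e)=(\lambda z-d)f(t(e))-zf(o(e))=zF(e).
\end{equation}
Thus $|F|$ is a $\sqrt d$-subsolution. We improve on this by examining the case of equality in the triangle inequality.

\begin{proposition}\label{prop:three}
Let $I\subset(-2\sqrt d,2\sqrt d)\setminus\{0\}$ be compact. There exists $\tau_0=\tau_0(d,I)\in(0,\frac12]$ such that, for $\lambda\in I$ and $0<\tau\le\tau_0$, we have
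\[
B^3\left(|F|^{1-\tau}\right)\ge\left(d^{\frac32}+\frac\tau2\right)|F|^{1-\tau}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the finite directed tree which consists of a root edge $e_0$ and three further generations of edges, where each edge of generation $0$, $1$, or $2$ has $d$ successors. Let $\mathcal L$ be the set of the $d^3$ edges of generation $3$. The non-backtracking paths that start with a given edge of $G$ unfold to $\mathcal T$. It is therefore enough to consider real functions $f$ on the vertices of $\mathcal T$ which satisfy \eqref{eq:eigen} for all $e\notin\mathcal L$. The claim is trivial if $F(e_0)=0$, so by homogeneity we assume that $|F(e_0)|=1$. We have to show that
\begin{equation}\label{eq:three}
\sum_{e\in\mathcal L}|F(e)|^{1-\tau}\ge d^{\frac32}+\frac\tau2.
\end{equation}
Since $\tau\le\frac12$, this is clear if $|F(e)|>4d^3$ for some $e\in\mathcal L$.

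Let $\mathcal K$ be the set of the remaining pairs $(\lambda,f)$ with $\lambda\in I$. By \eqref{eq:BF}, the values of $F$ on all edges of $\mathcal T$ are bounded on $\mathcal K$. We have $\Im(F(e))=\Im(z)f(t(e))$, and $\Im(z)$ is bounded away from $0$ for $\lambda\in I$. Together with \eqref{def:F}, this shows that $f$ is bounded. Hence $\mathcal K$ is compact. Consider the continuous functions on $\mathcal K$ given by
\[
X:=\sum_{e\in\mathcal L}|F(e)|-d^{\frac32},\qquad Y:=-\sum_{e\in\mathcal L}|F(e)|\log|F(e)|,
\]
where $0\log(0):=0$. As $\sum_{e\in\mathcal L}F(e)=z^3F(e_0)$, we have $X\ge0$. We claim that
\begin{equation}\label{eq:claim}
X=0\quad\Longrightarrow\quad Y>\frac12.
\end{equation}

Suppose that $X=0$. Then $F(e)$ is a non-negative multiple of $z^3F(e_0)$ for each $e\in\mathcal L$. By \eqref{eq:BF}, the values of $F$ in generation $j$ are then non-negative multiples of $z^jF(e_0)$. So, for $e\notin\mathcal L$, we have $\sum_{e\to e'}|F(e')|=\sqrt d|F(e)|$, and in particular
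\begin{equation}\label{eq:up}
|F(e')|\le\sqrt d\,|F(e)|\qquad(e\to e').
\end{equation}
Assume in addition that $b:=f(t(e))\ne0$. The values $F(e')$ with $e\to e'$ lie on the line $\R z-b$. This line does not contain $0$, so it meets a ray from the origin at most once. Thus all of these values coincide, and \eqref{eq:eigen} gives
\begin{equation}\label{eq:down}
|F(e')|=\frac{|F(e)|}{\sqrt d},\qquad f(t(e'))=\frac{\lambda f(t(e))-f(o(e))}{d}\qquad(e\to e').
\end{equation}

Now let $e_0\to e_1\to e_2\to e_3$ be a path with $F(e_3)\ne0$, and set $b_j:=f(t(e_j))$. By \eqref{eq:up}, $F(e_1)$ and $F(e_2)$ are non-zero. Hence $(b_0,b_1)\ne(0,0)$ and $(b_1,b_2)\ne(0,0)$. If $b_0=0$, then $b_1\ne0$, and \eqref{eq:down} gives $b_2=\frac{\lambda b_1}{d}\ne0$ because $\lambda\ne0$. So at most one of $b_0$, $b_1$, and $b_2$ vanishes. Therefore \eqref{eq:down} applies to at least two of the three steps, and $|F(e_3)|\le d^{-\frac12}$. It follows that $Y\ge\frac12d^{\frac32}\log(d)>\frac12$, which is \eqref{eq:claim}.

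By \eqref{eq:claim}, $X$ is bounded away from $0$ on the compact subset of $\mathcal K$ where $Y\le\frac12$. Since $Y$ is bounded, there exists $\tau_0\in(0,\frac12]$ such that $\frac X{\tau_0}+Y\ge\frac12$ on all of $\mathcal K$. For $0<\tau\le\tau_0$, the inequality $y^{1-\tau}\ge y-\tau y\log(y)$ for $y\ge0$ now yields
\[
\sum_{e\in\mathcal L}|F(e)|^{1-\tau}\ge d^{\frac32}+X+\tau Y\ge d^{\frac32}+\tau\left(\frac X{\tau_0}+Y\right),
\]
and \eqref{eq:three} follows.
\end{proof}

\subsection{The exponent zero}
Our second subsolution depends only on the support.

\begin{lemma}\label{lem:zero}
Let $S\subset V$ be non-empty. Suppose that every edge with exactly one endpoint in $S$ has a successor whose terminus lies in $S$. Then there is a non-zero $\theta_d$-subsolution which is supported on the edges with an endpoint in $S$.
\end{lemma}

\begin{proof}
Write $\theta=\theta_d$ and define
\[
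u(e):=\begin{cases}
1&\text{if }o(e)\in S,\ t(e)\notin S,\\
\theta&\text{if }o(e)\notin S,\ t(e)\in S,\\
\frac d\theta&\text{if }o(e)\in S,\ t(e)\in S,\\
0&\text{otherwise}.
\end{cases}
\]
As $\theta<d$, we have $u\ge1$ on all edges with origin in $S$. In the first case, some successor of $e$ enters $S$, so $Bu(e)\ge\theta$. In the second case, some successor has both endpoints in $S$, so $Bu(e)\ge d-1+\frac d\theta=\theta^2$. In the third case, $Bu(e)\ge d$. Hence $Bu\ge\theta u$.
\end{proof}

\subsection{Intermediate exponents}
For large eigenvalues, we choose the exponent according to $\lambda$. We first need a quantitative form of the subadditivity of $h\mapsto h^\sigma$.

\begin{lemma}\label{lem:sub}
Let $L>1$, $0<\sigma<1$, and $\kappa:=L^\sigma$, and let $\theta$ satisfy $\frac1\kappa-\frac1L=\frac4\theta$. For $h_1,\dots,h_d\ge0$ with sum $H$, we have
\[
\sum_{j=1}^d\left(h_j^\sigma-\frac2\theta\min\left(1,\kappa h_j^\sigma\right)\right)\ge H^\sigma-\frac{2\kappa}\theta.
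\]
\end{lemma}

\begin{proof}
Note that $1<\kappa<\frac\theta4$. The left-hand side is at least $(1-\frac{2\kappa}\theta)H^\sigma$, which settles the case $H\le1$.

Let $H>1$, $y_j:=\frac{h_j}H$, and $\psi(y):=y^\sigma-y$. The function $\psi$ is concave and non-negative on $[0,1]$, and
\[
\sum_{j=1}^dh_j^\sigma-H^\sigma=\sum_{j=1}^dH^\sigma\psi(y_j).
\]
At most one index has $y_j>\frac12$, and the term subtracted for this index is at most $\frac2\theta\le\frac{2\kappa}\theta$. It thus suffices to show that $H^\sigma\psi(y_j)\ge\frac2\theta\min(1,\kappa h_j^\sigma)$ whenever $y_j\le\frac12$. If $y_j\le\frac1L$, then
\[
H^\sigma\psi(y_j)=h_j^\sigma\left(1-y_j^{1-\sigma}\right)\ge h_j^\sigma\left(1-\frac\kappa L\right)=\frac{4\kappa}\theta h_j^\sigma.
\]
If $\frac1L<y_j\le\frac12$, then concavity on $[\frac1L,1]$ gives
\[
H^\sigma\psi(y_j)\ge\frac{1-y_j}{1-\frac1L}\,\psi\left(\frac1L\right)\ge\frac12\cdot\frac4\theta.\qedhere
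\]
\end{proof}

\begin{proposition}\label{prop:large}
Let $f$ be an eigenvector with eigenvalue $\lambda\ne0$, let $\theta>0$, and set $\kappa:=\frac{|\lambda|\theta}{\theta+4|\lambda|}$. Suppose that
\[
\kappa>1\qquad\text{and}\qquad\theta^2-d\le\kappa(\theta-2).
\]
Define $\sigma\in(0,1)$ by $|\lambda|^\sigma=\kappa$ and let $\phi:=|f|^\sigma$. Then
\[
u(e):=(\theta-\kappa)\phi(t(e))+\big|\phi(o(e))-\kappa\phi(t(e))\big|
\]
is a non-zero $\theta$-subsolution.
\end{proposition}

\begin{proof}
We have $1<\kappa<|\lambda|$ and $\kappa<\frac\theta4$. So $\sigma$ is well defined, $u\ge0$, and $u\ne0$. Fix $e\in E$, write $v:=o(e)$ and $w:=t(e)$, and let $h_1,\dots,h_d$ be the values of $|f(t(e'))|$ for $e\to e'$. By \eqref{eq:eigen}, their sum $H$ is at least $||f(v)|-|\lambda f(w)||$. As $|a^\sigma-b^\sigma|\le|a-b|^\sigma$ for $a,b\ge0$, we get
\begin{equation}\label{eq:H}
H^\sigma\ge|\phi(v)-\kappa\phi(w)|.
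\end{equation}
Using $|a-b|=a+b-2\min(a,b)$, we compute
\[
Bu(e)=d\phi(w)+\theta\sum_{j=1}^d\left(h_j^\sigma-\frac2\theta\min\left(\phi(w),\kappa h_j^\sigma\right)\right).
\]
If $\phi(w)=0$, then $Bu(e)\ge\theta H^\sigma\ge\theta\phi(v)=\theta u(e)$. Otherwise, we may rescale $f$ so that $\phi(w)=1$. Lemma~\ref{lem:sub} with $L=|\lambda|$ and \eqref{eq:H} then give
\[
Bu(e)\ge d-2\kappa+\theta|\phi(v)-\kappa|\ge\theta(\theta-\kappa)+\theta|\phi(v)-\kappa|=\theta u(e).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:Lp} and Corollary~\ref{cor:flat}}\label{sec:Lp}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
All constants in this proof depend only on $d$, $I$, $p$, and $q$.

\noindent(1) Let $\tau:=\min(\tau_0,1-\frac q2)$, with $\tau_0$ from Proposition~\ref{prop:three}, and set $\sigma:=1-\tau$. Then $q\le2\sigma$. Define $\theta>\sqrt d$ by $\theta^3=d^{\frac32}+\frac\tau2$, and choose $\delta>0$ with $2\sqrt d+\delta<\theta+\frac d\theta$. With $F$ as in \eqref{def:F}, let
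\[
u_0:=|F|^\sigma,\qquad u:=\theta^2u_0+\theta Bu_0+B^2u_0.
\]
By Proposition~\ref{prop:three}, $Bu-\theta u=B^3u_0-\theta^3u_0\ge0$. Furthermore, $u\ge\theta^2u_0$ and $\sum_eu(e)=(\theta^2+\theta d+d^2)\sum_eu_0(e)$. Proposition~\ref{prop:key} thus yields $c_1>0$ with
\begin{equation}\label{eq:RH-F}
\left(\sum_{e\in E}|F(e)|^\sigma\right)^2\ge c_1n\sum_{e\in E}|F(e)|^{2\sigma}.
\end{equation}
From \eqref{def:F}, we obtain
\[
|F(e)|\le\sqrt d\,|f(t(e))|+|f(o(e))|,\qquad\left(z^2-1\right)f(t(e))=zF(e)+F(\overline e),
\]
where $|z^2-1|\ge d-1\ge1$. Hence, for $0<s\le2$, the sums $\sum_e|F(e)|^s$ and $\sum_v|f(v)|^s$ agree up to factors depending only on $d$. So \eqref{eq:RH-F} implies that $\|f\|_{2\sigma}\le C_1\|f\|_\sigma$ for some $C_1>0$.

Now let $p':=\min(p,\frac\sigma2)$ and define $\alpha\in(0,1)$ by $\frac1\sigma=\frac\alpha{p'}+\frac{1-\alpha}{2\sigma}$. By H\"older's inequality,
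\[
\|f\|_{2\sigma}\le C_1\|f\|_\sigma\le C_1\|f\|_{p'}^\alpha\|f\|_{2\sigma}^{1-\alpha}.
\]
As $\|f\|_s$ is non-decreasing in $s$, we conclude that $\|f\|_q\le\|f\|_{2\sigma}\le C_1^{1/\alpha}\|f\|_p$.

\noindent(2) H\"older's inequality gives $\frac1n\sum_{v\in S}|f(v)|^p\le(\frac{|S|}n)^{1-\frac pq}\|f\|_q^p$, and we apply (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
We use Theorem~\ref{thm:Lp} with $p=1$ and with $q\in(1,2)$ such that $\frac1q\le\frac12+\varepsilon$. Since $\sum_v|f(v)|^q\ge\sum_vf(v)^2=1$, part (1) gives $\|f\|_1\ge C^{-1}n^{-\frac12-\varepsilon}$. The set $S$ of vertices with $|f(v)|\ge\frac12\|f\|_1$ carries at least half of $\sum_v|f(v)|$. Hence part (2) gives $|S|\ge(2C)^{-\frac q{q-1}}n$.
\end{proof}

\section{Proof of Theorems~\ref{thm:support}, \ref{thm:large}, and~\ref{thm:quat}}\label{sec:support}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
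At most $2(d+1)|S|$ edges have an endpoint in a set $S$. By Proposition~\ref{prop:key} with $\theta=\theta_d$, there is thus $c=c(d,\mu)>0$ such that $|S|\ge cn$ for every set $S$ as in Lemma~\ref{lem:zero}.

\noindent(1) Let $S:=\supp(f)$. If $e$ has exactly one endpoint in $S$, then the right-hand side of \eqref{eq:eigen} is non-zero in $K$, since $\lambda\ne0$. So some successor of $e$ has its terminus in $S$, and Lemma~\ref{lem:zero} applies.

\noindent(2) Suppose that no closed neighborhood contains exactly one element of $S$. Then every vertex of $S$ has a neighbor in $S$, and every vertex outside of $S$ with a neighbor in $S$ has at least two of them. Thus Lemma~\ref{lem:zero} applies, which contradicts $|S|<cn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $\gamma:=\frac{\Lambda(\sqrt d-2)}{\sqrt d+4\Lambda}>0$ and define $\theta>\sqrt d>2$ by $\theta-\frac d\theta=\gamma$. Then $\theta+\frac d\theta=\sqrt{4d+\gamma^2}>\mu$. Let $f$ be an eigenvector with $|\lambda|\ge\Lambda$, and let $\kappa$ be as in Proposition~\ref{prop:large}. The function $\frac{y(x-2)}{x+4y}$ is increasing in $x>2$ and in $y>0$. Hence
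\begin{equation}\label{eq:theta}
\theta^2-d=\theta\gamma\le\theta\,\frac{|\lambda|(\theta-2)}{\theta+4|\lambda|}=\kappa(\theta-2).
\end{equation}

If $\kappa>1$, then Proposition~\ref{prop:large} gives a non-zero $\theta$-subsolution supported on the edges with an endpoint in $\supp(f)$. The claim then follows from Proposition~\ref{prop:key}, as $\theta$ depends only on $d$ and $\Lambda$.

If $\kappa\le1$, then \eqref{eq:theta} yields
\[
\theta^3-(d-1)\theta-d=(\theta+1)\left(\theta^2-d\right)-\theta(\theta-1)\le(\theta+1)(\theta-2)-\theta(\theta-1)=-2.
\]
So $\theta<\theta_d$ and $\mu<\mu_d^*$, and the claim follows from Theorem~\ref{thm:support}~(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quat}]
Choose a prime $r\equiv11\pmod{12}$ with $r\nmid\ell DM$, and let $\mathcal O'\subset\mathcal O$ be an Eichler order of level $Mr$. The left order of each class in $\Cl(\mathcal O')$ is again an Eichler order of level $Mr$, so the characteristic polynomials of its elements split modulo $r$. The polynomials $x^2+1$ and $x^2\pm x+1$ are irreducible modulo $r$. Hence these orders have no units other than $\pm1$.

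By facts (1) and (2) of Section~\ref{subsec:Brandt}, the Brandt matrix of $\mathcal O'$ is the adjacency matrix of an $(\ell+1)$-regular graph with $\lambda_2\le2\sqrt\ell$. By fact (3), the pullback $\varphi'$ of $\varphi$ is an eigenvector over $K$ with non-zero eigenvalue, and the fibers of $\Cl(\mathcal O')\to\Cl(\mathcal O)$ have between $\frac{r+1}{12}$ and $r+1$ elements. With $c=c(\ell,2\sqrt\ell)$ from Theorem~\ref{thm:support}, we obtain
\[
(r+1)|\supp(\varphi)|\ge|\supp(\varphi')|\ge c\,|\Cl(\mathcal O')|\ge\frac{c(r+1)}{12}|\Cl(\mathcal O)|.
\]
So we may take $c_\ell=\frac c{12}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}
All upper bounds come from the following construction.

\begin{proposition}\label{prop:construction}
Let $H_0$ be a finite connected simple graph with at least one edge, degrees at most $d+1$, and spectral radius $\rho$. Suppose that $\theta\ge\sqrt d$ satisfies
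\begin{equation}\label{eq:condition}
\rho+\frac{2d\theta}{\theta^2+1}\le\theta+\frac d\theta.
\end{equation}
Then $\mu_d(\lambda)\le\theta+\frac d\theta$ for every eigenvalue $\lambda$ of $H_0$, and this bound is realized by simple graphs whose girth tends to infinity.
\end{proposition}

\begin{proof}
Write $x:=\theta+\frac d\theta\ge2\sqrt d$. Take two copies of $H_0$ and denote the copies of a vertex $v$ by $v^+$ and $v^-$. For each $v$, add $d+1-\deg(v)$ new vertices, called {\it connectors}, and join each of them to $v^+$ and $v^-$. Call the resulting graph $H_1$. Given a $\lambda$-eigenvector $f_0$ of $H_0$, set $f(v^\pm):=\pm f_0(v)$ and let $f$ vanish on the connectors. Then $f$ is a $\lambda$-eigenvector of $H_1$ which vanishes at all vertices of degree less than $d+1$.

Fix an integer $r\ge3$. Free groups are residually finite, so $H_1$ has a finite cover of girth greater than $r$. Let $H$ be the disjoint union of two copies of this cover, and pull $f$ back to $H$. Each connector of $H$ lacks $d-1$ edges, and the total number $m$ of missing edges is even. Let $\widetilde H$ be the $(d+1)$-regular graph obtained from $H$ by attaching an infinite rooted $d$-ary tree along each missing edge.

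We first show that the adjacency operator of $\widetilde H$ has norm at most $x$ on $\ell^2$. Let $y>0$ be the Perron eigenvector of $H_0$. Define $g>0$ on $\widetilde H$ to be $y(v)$ at the vertices above $v^\pm$ and $\frac{2\theta}{\theta^2+1}y(v)$ at the connectors adjacent to them, and let $g$ decrease by a factor $\theta$ with each step into the attached trees. Then $Ag=xg$ on the trees. The same holds at a connector, because $\frac{\theta^2+1}\theta+\frac{d-1}\theta=x$. At a vertex above $v^\pm$, we have
\[
Ag=\left(\rho+(d+1-\deg(v))\frac{2\theta}{\theta^2+1}\right)g\le xg,
\]
by \eqref{eq:condition} and $\deg(v)\ge1$. The Schur test gives the bound for the norm.

Next we replace the trees by a finite graph. By Lemma~\ref{lem:Friedman}, there is an arbitrarily large simple $(d+1)$-regular graph $R$ of girth greater than $4r$ whose non-trivial eigenvalues are at most $2\sqrt d+\frac1r$ in absolute value. If $R$ is large, then it contains $\frac m2$ undirected edges at mutual distance greater than $4r$. Delete them, and join their $m$ endpoints to the connectors of $H$, one for each missing edge. The resulting graph $G$ is simple and $(d+1)$-regular, and $f$, extended by zero, is a $\lambda$-eigenvector of $G$. The vertices at distance at most $r$ from $H$ induce the same graph in $G$ as in $\widetilde H$. In particular, their number $N$ is independent of $R$, and $G$ has girth greater than $r$.

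It remains to bound $\lambda_2(G)$. Let $\xi\colon V\to\R$ satisfy $\langle\xi,\xi\rangle=1$ and $\sum_v\xi(v)=0$. Define
\[
\omega(v):=\frac\pi2\min\left(1,\frac{\max(0,\dist(v,H)-1)}{r-1}\right),\qquad\xi_1:=\xi\cos(\omega),\qquad\xi_2:=\xi\sin(\omega).
\]
Then $\langle\xi_1,\xi_1\rangle+\langle\xi_2,\xi_2\rangle=1$ and
\begin{align*}
\langle A\xi,\xi\rangle-\langle A\xi_1,\xi_1\rangle-\langle A\xi_2,\xi_2\rangle&=\sum_{e\in E}\xi(o(e))\xi(t(e))\big(1-\cos(\omega(o(e))-\omega(t(e)))\big)\\
&\le\frac{\pi^2(d+1)}{8(r-1)^2}.
\end{align*}
We may view $\xi_1$ as a function on $\widetilde H$, so $\langle A\xi_1,\xi_1\rangle\le x\langle\xi_1,\xi_1\rangle$. The function $\xi_2$ vanishes on $H$ and at the endpoints of the deleted edges, so its quadratic form is the same in $G$ as in $R$. As $\sum_v\xi_2(v)=\sum_v(\sin(\omega(v))-1)\xi(v)$ has absolute value at most $\sqrt N$, we get
\[
\langle A\xi_2,\xi_2\rangle\le\left(2\sqrt d+\frac1r\right)\langle\xi_2,\xi_2\rangle+\frac{(d+1)N}{|R|}.
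\]
Combining these estimates gives
\[
\lambda_2(G)\le x+\frac1r+\frac{\pi^2(d+1)}{8(r-1)^2}+\frac{(d+1)N}{|R|}.
\]
Since $|\supp(f)|\le N$, the proposition follows by taking $|R|\ge rN$ and letting $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Condition \eqref{eq:condition} holds if $\theta-\frac d\theta=\rho$. Thus, for $H_0$, $\rho$, and $\lambda$ as in Proposition~\ref{prop:construction},
\begin{equation}\label{eq:mu-upper}
\mu_d(\lambda)^2\le4d+\rho^2.
\end{equation}
For $d\ge5$ and $\lambda\ne0$, Theorem~\ref{thm:large} gives
\begin{equation}\label{eq:mu-lower}
\mu_d(\lambda)^2\ge4d+\lambda^2\left(\frac{\sqrt d-2}{\sqrt d+4|\lambda|}\right)^2.
\end{equation}

\noindent(1) The lower bound is Theorem~\ref{thm:support}~(1). For the upper bound, let $H_0$ be a single edge, which has $\rho=1$ and eigenvalues $\pm1$, and let $\theta=\theta_d$. Then $d=\frac{\theta(\theta^2+1)}{\theta+1}$, and hence
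\[
\theta+\frac d\theta-\frac{2d\theta}{\theta^2+1}=\theta+\frac{\theta^2+1-2\theta^2}{\theta+1}=1.
\]
So \eqref{eq:condition} holds, and Proposition~\ref{prop:construction} gives $\mu_d(\pm1)\le\mu_d^*$.

\noindent(2) The upper bound is \eqref{eq:mu-upper}. For the lower bound, (1) allows us to assume that $12\lambda<\sqrt d$. As $\lambda\ge1$, we then have $d>144$ and $\frac{\sqrt d-2}{\sqrt d+4\lambda}\ge1-\frac{6\lambda}{\sqrt d}>0$. Inserting this into \eqref{eq:mu-lower} gives the claim.

\noindent(3) Let $0<|\lambda|\le2\sqrt d$. Since $\theta_d>\sqrt2$, part (1) and \eqref{def:mu-star} show that $\mu_d(\lambda)^2-4d\ge\frac1{36}$. This proves the lower bound if $|\lambda|\le6$. Otherwise $d>9$, and \eqref{eq:mu-lower} gives $\mu_d(\lambda)^2-4d\ge\frac{\lambda^2}{27^2}$.

For the upper bound, let $1\le k\le d$ and $m\ge2$, and let $H_0$ be the rooted tree with $m$ levels in which each vertex outside the last level has $k$ children. Functions that are constant on each level give the eigenvalues $2\sqrt k\cos(\frac{\pi j}{m+1})$ for $1\le j\le m$, and $\rho$ is the one with $j=1$. Those eigenvalues $\lambda$ with $\lambda^2>4(k-1)$ satisfy $\rho^2<4k<\lambda^2+4$. As $k$ and $m$ vary, they form a dense subset of $[-2\sqrt d,2\sqrt d]$, and we conclude by \eqref{eq:mu-upper}.
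\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}
The following questions are not answered by our results.
\begin{enumerate}
\item The gain in Proposition~\ref{prop:three} disappears as $\tau\to0$. Theorem~\ref{thm:Lp} therefore does not cover $q=2$ and does not imply quantum unique ergodicity. For Ramanujan graphs and $\lambda\in I$, it gives $\|f\|_2\le n^{o(1)}\|f\|_1$. Can $n^{o(1)}$ be replaced by a power of $\log(n)$?
\item At $\lambda=\pm2\sqrt d$, the number $z$ in \eqref{def:F} is real and the proof of Proposition~\ref{prop:three} breaks down. Theorems~\ref{thm:support} and~\ref{thm:large} still apply there. Does Theorem~\ref{thm:Lp} hold uniformly up to the edges of the spectrum?
\item By Remark~\ref{rmk:AGS}, the best constant in the theorem of Alon, Ganguly, and Srivastava lies between $2.012$ and $2.122$ for large $d$. What is its value?
\item The localized eigenvectors in \cite{KK} are not eigenfunctions of the other Hecke operators. Does Theorem~\ref{thm:quat} hold with an absolute constant for simultaneous eigenfunctions of all Hecke operators over a finite field, with no condition on the eigenvalues?
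\end{enumerate}

\end{document}
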